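# Global finite-dimensional observer-based stabilization of 3D channel flow by delayed wall transpiration

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that plane Poiseuille flow of the 3D Navier–Stokes equations can be globally exponentially stabilized at every Reynolds number by blowing and suction at the walls. The actuation is wall-normal, has zero net mass flux at each wall, and acts after an arbitrary known delay. The flow is driven by a constant pressure gradient or at a constant flow rate. We measure finitely many Fourier coefficients of the wall shear stress and one further scalar. Near the laminar flow, the controller is a finite-dimensional observer followed by a chain of sub-predictors. When its state reaches a threshold, a short traveling wave of transpiration is applied for a fixed time. The wave creates an effective slip that flattens the mean profile and makes large disturbances decay. The result holds for all Leray–Hopf solutions, with bounded inputs and with any decay rate below $\pi^2/(4\,\mathrm{Re})$. No rate above this value is possible.

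*Keywords:* Navier–Stokes equations, distributed parameter systems, time-delay systems, observer-based control.

## 1. Introduction

Making a turbulent channel flow laminar by blowing and suction is a benchmark problem of flow control [1, 18]. In its standard form, the actuation is normal to the walls and has zero net mass flux. The *linearized* flow was stabilized at arbitrary Reynolds numbers by backstepping in [27], and by wall-normal feedback in [4, 22, 26]. *Local* boundary stabilization of the nonlinear equations was obtained in [2, 5].

*Global* stabilization of 2D channel flow by wall feedback was proved in [3] for small Reynolds numbers. At large Reynolds numbers, stabilization of large disturbances was achieved with forces acting inside the fluid [24, 25], and global controllability with no-slip walls was achieved in [8] with the help of a distributed force. Relaminarization by wall transpiration has been observed in simulations [15, 20].

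For parabolic PDEs, finite-dimensional output feedback can be designed by modal decomposition. Katz and Fridman [17] combined dynamic extension, a nonlinear finite-dimensional observer and a chain of sub-predictors (see also [11, 23]) to stabilize a 1D semilinear heat equation with a large input delay. Their result is global for small enough Lipschitz constants. A recent observer-based design for the multi-dimensional Kuramoto–Sivashinsky equation [6] is local.

To the best of our knowledge, global stabilization of Poiseuille flow by wall transpiration at large Reynolds numbers has remained open, even in 2D, with state feedback and without delay. We solve this problem in 3D, with finite-dimensional output feedback and an arbitrary input delay (Theorem 3.1).

We first carry the architecture of [17] over to the channel. Its spillover is bounded by a small-gain argument, as in [9]. We then show that a traveling wave of transpiration brings every bounded set of flows into the region of attraction of this controller. Such waves are known to pump fluid [14, 21], and flattening the mean profile is known experimentally to destroy turbulence [19]. The quadratic effect of normal controls on the mean flow was used for a local result in [7]. The new step is a boundary-layer construction that turns these effects into an energy estimate for all weak solutions at every Reynolds number. We also use Hopf's background flow [16], the balance between drag and dissipation, and the familiar idea of switching between a local and a global controller.

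*Notations and preliminaries:* The channel is $\Omega=(\mathbb R/\ell_1\mathbb Z)\times(-1,1)\times(\mathbb R/\ell_3\mathbb Z)$, with walls $\Gamma_\pm=\{x_2=\pm1\}$. We write $x'=(x_1,x_3)$ and $\varrho=1-|x_2|$. The unit vectors are $\mathbf e_j$. The inner product and norm of $L^2(\Omega)$ are $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$. For a function of time, $\|g\|_{\delta,T}$ is the $L^2(0,T)$ norm of $e^{\delta t}g$, and $\|g\|_\delta=\|g\|_{\delta,\infty}$. Constants $C$ may change from line to line. We rely on two classical results.

**Lemma 1.1** (Poincaré and Hardy). *If $d\in H^1_0(\Omega)$, then $\frac\pi2\|d\|\le\|\partial_2d\|$ and $\|d/\varrho\|\le2\|\partial_2d\|$.*

**Lemma 1.2** (maximal regularity [10]). *Let $\mathcal A$ generate an analytic semigroup on a Hilbert space $\mathcal H$, with spectrum in $\operatorname{Re}\lambda<-\delta$. Let $\|\cdot\|_{1/2}$ be the norm of $(\mathcal H,D(\mathcal A))_{1/2,2}$. Then solutions of $\dot X=\mathcal AX+g$ satisfy*

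$$\|\dot X\|_\delta+\|\mathcal AX\|_\delta+\sup_{t\ge0}e^{\delta t}\|X(t)\|_{1/2}\le C\big(\|X(0)\|_{1/2}+\|g\|_\delta\big).$$

## 2. Finite-dimensional observer-based control near the laminar flow

### 2.1. Problem formulation

Let $\nu=1/\mathrm{Re}>0$. We consider

$$\begin{aligned}&V_t+(V\cdot\nabla)V-\nu\Delta V+\nabla p=G(t)\mathbf e_1,\qquad \operatorname{div}V=0,\\ &V|_{\Gamma_\pm}=\varphi_\pm(x',t)\,\mathbf e_2,\qquad \int\varphi_\pm\,dx'=0,\end{aligned}\tag{2.1}$$

with $p$ periodic in $x'$, in either of two cases:

- **(P)** constant pressure gradient: $G\equiv2\nu$;
- **(Q)** constant flow rate: $G(t)$ is such that the mean of $V_1$ over $\Omega$ equals $2/3$.

The controller sets $\varphi_\pm(\cdot,t)$ at time $t-r$, where $r>0$ is a known delay, and $\varphi_\pm=0$ for $t\le r$. If the plant has no delay, one can be added in the controller.

The target is $U\mathbf e_1$ with $U=1-x_2^2$. The deviation $w=V-U\mathbf e_1$ satisfies

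$$w_t+\mathcal Lw+(w\cdot\nabla)w+\nabla p=(G-2\nu)\mathbf e_1,\qquad \mathcal Lw=-\nu\Delta w+U\partial_1w+U'w_2\mathbf e_1 .\tag{2.2}$$

Let $H$ be the space of solenoidal $L^2$ fields $v$ with $v_2=0$ on the walls. In case (Q) we also require $\int v_1=0$. Let $\mathbb P$ be the orthogonal projection onto $H$, and let $\mathcal V=H\cap H^1_0$. We fix

$$0<\delta<\delta_0:=\nu\pi^2/4 .$$

For a wave vector $n=(n_1,n_3)\in\frac{2\pi}{\ell_1}\mathbb Z\times\frac{2\pi}{\ell_3}\mathbb Z$, $n\ne0$, and a function $f(x_2)$, the field

$$\Xi[n,f]=\big(in_1f'/|n|^2,\ f,\ in_3f'/|n|^2\big)e^{in\cdot x'}$$

is solenoidal. Let $\mathcal K$ be the finite set of wave vectors with $0<|n|^2<1/\nu$.

*Actuation.* In this section $\varphi_\pm$ are real trigonometric polynomials with wave vectors in $\mathcal K$. Their coefficients form a vector $a\in\mathbb R^m$, $m=2|\mathcal K|$. Using fields $\Xi[n,f]$ with $f'(\pm1)=0$, we fix a smooth solenoidal lifting $\mathcal Da$ of these wall values, linear in $a$.

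*Measurement.* For a smooth $\Psi\in H$, let $y^\Psi=\nu\int_{\partial\Omega}\partial_{\mathbf n}w\cdot\Psi$, where $\mathbf n$ is the outer normal. The output $y$ consists of the $y^\Psi$ for which $\Psi$ equals $(n_1,0,n_3)\cos(n\cdot x')$ or $(n_1,0,n_3)\sin(n\cdot x')$ on one wall and vanishes on the other, with $n\in\mathcal K$. Such $\Psi$ are obtained from $\Xi[n,f]$ with $f(\pm1)=0$. Thus $y$ is a vector of Fourier coefficients of the wall shear stress.

We measure one more scalar $y_0$:

- in case (P), $y_0=-2\nu\int w_1$, the deficit of flow rate, and we put $\Psi_0=U\mathbf e_1$;
- in case (Q), $y_0=y^{\Psi_0}$ with $\Psi_0=(U-\frac23)\mathbf e_1$, which is $2/3$ of the excess wall friction.

### 2.2. Well-posedness

Call a field $W$ *admissible* if it is solenoidal, is locally Lipschitz in $t$ with values in $C^2(\overline\Omega)$, has the wall values in (2.1), and has the prescribed flow rate in case (Q). Put

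$$\mathcal R(W)=W_t+(W\cdot\nabla)W-\nu\Delta W-2\nu\mathbf e_1 .$$

A *Leray–Hopf solution* is a field $V$ with the following properties. The difference $d=V-W$ is weakly continuous in $H$ and belongs to $L^2_{loc}([0,\infty);\mathcal V)$. Equation (2.1) holds against test fields in $\mathcal V$. Finally,

$$\tfrac12\|d(t)\|^2+\nu\int_s^t\|\nabla d\|^2\le\tfrac12\|d(s)\|^2-\int_s^t\big\langle(d\cdot\nabla)W+\mathcal R(W),\,d\big\rangle\tag{2.3}$$

for $s=0$ and almost every $s>0$, and for all $t>s$. We call such times $s$ *good*.

We use three classical facts (see [12]; the periodic geometry, the constraint in (Q) and the smooth field $W$ do not affect the proofs).

1. For given wall data, a solution exists for every initial state.
2. If (2.3) holds for one admissible $W$, it holds for all of them, with the same good times.
3. A solution coincides with any strong solution, $d\in L^\infty(\mathcal V)\cap L^2(H^2)$, that has the same wall data and the same value at a good time.

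As usual, we write (2.3) as a differential inequality and integrate it from good times only.

Testing (2.2) with a smooth $\Psi\in H$ gives, for strong solutions,

$$y^\Psi=\tfrac d{dt}\langle w,\Psi\rangle+\nu\langle\nabla w,\nabla\Psi\rangle+\big\langle U\partial_1w+U'w_2\mathbf e_1+(w\cdot\nabla)w,\Psi\big\rangle .\tag{2.4}$$

For weak solutions we take (2.4) as the definition of the wall stress. Each output is then the derivative of a continuous function. Now take $\Psi=\Psi_0$. The horizontal mean of $w_2$ is zero and $\langle\nabla w,\nabla\Psi_0\rangle=2\int w_1$, so in both cases

$$y_0=\tfrac d{dt}\langle w,\Psi_0\rangle-\int_\Omega U'w_1w_2 .\tag{2.5}$$

The outputs will enter the controller equations linearly and with constant coefficients, so the controller state is continuous. Since $r>0$, closed-loop solutions are constructed by steps of length $r$, on each of which the wall data are already known. For the same reason, fact 3 extends to the closed loop.

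### 2.3. Observer and sub-predictor design

Following [17], we use a dynamic extension. The controller generates $\alpha$ by $\dot\alpha=-\delta_0\alpha+u$, and the walls receive $a(t)=\alpha(t-r)$. With $v=w-\mathcal Da$ and $X=(v,a)\in H\times\mathbb R^m$, the plant becomes

$$\dot X=\mathcal AX+\mathcal Bu(t-r)+F(X),\qquad y=\mathcal CX,\tag{2.6}$$

where

$$\mathcal AX=\big(-\mathbb P\mathcal Lw+\delta_0\mathbb P\mathcal Da,\ -\delta_0a\big),\qquad\mathcal Bu=(-\mathbb P\mathcal Du,\ u),\qquad F(X)=\big(-\mathbb P(w\cdot\nabla)w,\ 0\big).$$

The operator $\mathcal A$, with domain $(\mathcal V\cap H^2)\times\mathbb R^m$, is a lower-order perturbation of the Stokes operator. It has compact resolvent and generates an analytic semigroup, and the space in Lemma 1.2 is $\mathcal V\times\mathbb R^m$. The operator $\mathcal C$ is bounded in the $H^{7/4}\times\mathbb R^m$ norm.

The next lemma is the Hautus test. Linear results of this kind appear in [4, 22, 26]. The proof below uses the classical fact that enstrophy is not produced when $U''$ is constant.

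**Lemma 2.1.** *Let $\operatorname{Re}\lambda>-\delta_0$. Then $\mathcal C$ is injective on $\ker(\lambda-\mathcal A)$, and $\mathcal B^*$ is injective on $\ker(\lambda-\mathcal A^*)$.*

**Proof.** Let $v$ be an eigenfunction of $-\mathbb P\mathcal L$ or of its adjoint, with eigenvalue $\lambda$. Each horizontal Fourier component $v_n$ solves the same equation, so

$$(\operatorname{Re}\lambda+\delta_0+\nu|n|^2)\|v_n\|^2\le\int|U'|\,|v_{n,1}|\,|v_{n,2}|\le\|v_n\|^2 .$$

Hence $v_n=0$ whenever its normal component vanishes, which is always the case for $n=0$. Also $v_n=0$ if $|n|^2\ge1/\nu$. It therefore suffices to show that the normal component $f(x_2)e^{in\cdot x'}$ vanishes for each $n\in\mathcal K$. Note that $f=f'=0$ at $\pm1$. Put $\Delta_n=\partial_2^2-|n|^2$.

*Observation.* An eigenvector of $\mathcal A$ has $a=0$. The function $\varpi=\Delta_nf$ satisfies the Orr–Sommerfeld equation

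$$(\lambda+in_1U)\varpi+2in_1f=\nu\Delta_n\varpi .$$

By incompressibility, zero output means $f''(\pm1)=0$, that is, $\varpi(\pm1)=0$. Multiply by $\bar\varpi$, integrate and take real parts. Since $\int f\bar\varpi$ is real, we get $(\operatorname{Re}\lambda+\delta_0)\int|\varpi|^2\le0$. Thus $\varpi=0$ and $f=0$.

*Control.* Let $\mathcal A^*(\psi,c)=\lambda(\psi,c)$ and $\mathcal B^*(\psi,c)=0$. Then $c=\mathcal D^*\psi$,

$$\lambda\psi-\nu\Delta\psi-U\partial_1\psi+U'\psi_1\mathbf e_2+\nabla q=0,\tag{2.7}$$

and $\langle\mathcal L\mathcal Da,\psi\rangle+\langle\mathcal Da,\lambda\psi\rangle=0$ for all $a$. On the walls, $\mathcal Da$ is normal and $\psi=0$, $\partial_2\psi_2=0$. Integration by parts therefore gives $\langle\mathcal Da,\nabla q\rangle=0$. Hence the Fourier coefficients $q_n$, $n\in\mathcal K$, vanish on both walls.

Fix $n\in\mathcal K$ and let $\mathcal M=\lambda-in_1U-\nu\Delta_n$. By (2.7), the coefficient of $n_3\psi_1-n_1\psi_3$ lies in the kernel of $\mathcal M$ with Dirichlet conditions. It vanishes because $\operatorname{Re}\lambda>-\delta_0$. Thus $\psi_n=\Xi[n,f]$.

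The tangential part of (2.7) now gives $|n|^2q_n=-\mathcal Mf'$, so $f'''(\pm1)=0$. The normal part becomes

$$\lambda\Delta_nf=\nu\Delta_n^2f+in_1\Delta_n(Uf)+2in_1f .$$

Let $f_1$ solve $\Delta_nf_1=f$ with $f_1'(\pm1)=0$. The function $\mathcal Mf-2in_1f_1$ is annihilated by $\Delta_n$, and its derivative vanishes at $\pm1$. Hence it is zero. Multiply it by $\bar f$, integrate and take real parts. Since $\int f_1\bar f$ is real, we get $(\operatorname{Re}\lambda+\delta_0)\int|f|^2\le0$. Thus $\psi=0$ and $c=0$. $\square$

Choose $\delta_1\in(\delta,\delta_0)$ such that $\mathcal A$ has no eigenvalue with real part $-\delta_1$. Let $\Pi$ be the spectral projection for $\operatorname{Re}\lambda>-\delta_1$, and identify its range with $\mathbb R^{N_0}$. On this range, set

$$X_0=\Pi X,\qquad A_0=\mathcal A\Pi,\qquad B_0=\Pi\mathcal B,\qquad C_0=\mathcal C\Pi,\qquad F_0=\Pi F .$$

By Lemma 2.1, there are gains $K_0,L_0$ such that the spectra of $A_0-B_0K_0$ and $A_0-L_0C_0$ lie in $\operatorname{Re}\lambda<-\delta_1$.

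Fix $\kappa>|A_0|+\delta_1$, and let $h=r/M$ with $M\in\mathbb N$. The controller is

$$\begin{aligned}
\dot z&=A_1z+B_1u(t-r),\\
\dot{\hat X}_0&=A_0\hat X_0+F_0(\hat X_0)+B_0u(t-r)+L_0\big(y-C_0\hat X_0-C_1z\big),\\
\dot{\hat X}_i&=A_0\hat X_i+F_0(\hat X_i)+B_0u(t-r+ih)+\kappa\big(\hat X_{i-1}(t)-\hat X_i(t-h)\big),\quad1\le i\le M,\\
\dot\alpha&=-\delta_0\alpha+u,\qquad u=-K_0\hat X_M,\qquad\dot{\bar y}=-\delta_0\bar y+y_0 .
\end{aligned}\tag{2.8}$$

Here $(\hat X_0,z)$ is an $N$-dimensional observer. Its part $z\in\mathbb R^{N-N_0}$ models the contribution of the stable modes to $y$, and $A_1,B_1,C_1$ are chosen below. The sub-predictor $\hat X_i(t)$ estimates $X_0(t+ih)$. The filtered signal $\bar y$ is needed only in Section 3. We write $\xi=(z,\hat X_0,\dots,\hat X_M,\alpha,\bar y)$.

**Remark 2.1.** As in [17], every link of the chain carries a projected copy of the nonlinearity. Near the laminar flow these terms are of higher order, and the proof below also works without them.

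### 2.4. $H^1$-stability analysis

Shift the initial time to $0$ and let

$$E=\|\nabla v(0)\|+\sup_{[-r,0]}|\xi| .$$

We first replace $F(X)$ in (2.6) by a given function $g$ with values in $H\times\{0\}$, and $F_0(\hat X_i)$ in (2.8) by given functions $g_i$. The resulting linear system is solvable by steps. Put $E'=E+\|g\|_\delta+\sum_i\|g_i\|_\delta$ and

$$e_i(t)=X_0(t+ih)-\hat X_i(t),\qquad Z(t)=X_0(t+r),\qquad\zeta=\mathcal C(I-\Pi)X-C_1z .$$

Then $u=-K_0(Z-e_M)$ and

$$\begin{aligned}
\dot e_0&=(A_0-L_0C_0)e_0-L_0\zeta+\Pi g-g_0,\\
\dot e_i&=A_0e_i-\kappa e_i(t-h)+\kappa e_{i-1}+\Pi g(t+ih)-g_i,\qquad1\le i\le M,\\
\dot Z&=(A_0-B_0K_0)Z+B_0K_0e_M+\Pi g(t+r).
\end{aligned}\tag{2.9}$$

The initial data of (2.9) are bounded by $CE'$, because the input acting on $[0,r]$ is part of the history.

Suppose that $\det(\lambda-A_0+\kappa e^{-\lambda h})=0$ with $\operatorname{Re}\lambda\ge-\delta_1$. Then $|\lambda|\le|A_0|+\kappa e^{\delta_1h}$ and

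$$\kappa-\delta_1\le|\lambda+\kappa|\le|A_0|+\kappa|1-e^{-\lambda h}| .$$

This is impossible for small $h$, and we fix $M$ accordingly. Every link of (2.9) is then exponentially stable with a rate larger than $\delta$ [13]. Hence, for all $T$,

$$\|u\|_{\delta,T}\le\gamma\|\zeta\|_{\delta,T}+CE',\tag{2.10}$$

where $\gamma>0$ does not depend on $N,A_1,B_1,C_1$.

Next, let $\mathcal G(t)=\mathcal Ce^{t\mathcal A}(I-\Pi)\mathcal B$. Analyticity and interpolation give $|\mathcal G(t)|\le Ct^{-7/8}e^{-\delta_1t}$. By the Weierstrass theorem, the functions $e^{-(\delta_0+j)t}$, $j\ge0$, span a dense subspace of $L^1(e^{\delta t}dt)$. We can therefore choose $N$, a diagonal $A_1\le-\delta_0I$, and $B_1,C_1$ such that

$$\int_0^\infty e^{\delta t}\big|\mathcal G(t)-C_1e^{tA_1}B_1\big|\,dt\le\frac{e^{-\delta r}}{2\gamma}.$$

Young's convolution inequality and Lemma 1.2, applied on $\ker\Pi$, give

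$$\|\zeta\|_{\delta,T}\le\tfrac1{2\gamma}\|u\|_{\delta,T}+CE' .$$

With (2.10), this yields $\|u\|_\delta+\|\zeta\|_\delta\le CE'$. Returning to (2.8), (2.9) and Lemma 1.2, we obtain

$$\|X\|_{\delta}^{(2)}+\|\xi\|_\delta+\sup_{t\ge0}e^{\delta t}\big(\|\nabla v\|+|a|+|\xi|\big)\le CE',\tag{2.11}$$

where $\|\cdot\|_\delta^{(2)}$ is the weighted norm of functions with values in $H^2\times\mathbb R^m$. This leads to the local result.

**Theorem 2.1.** *There exist $\varepsilon_*>0$ and $C_*\ge1$ with the following property. Let the controller (2.8) run on $[t_*,T)$, where $t_*$ is a good time, and let $\dot\alpha=-\delta_0\alpha+u$ hold also on $[t_*-r,t_*]$. If*

$$E=\|\nabla v(t_*)\|+\sup_{[t_*-r,t_*]}|\xi|\le\varepsilon_*,$$

*then the solution is strong on $[t_*,T)$, and*

$$\|\nabla v(t)\|+|a(t)|+|\xi(t)|\le C_*Ee^{-\delta(t-t_*)},\qquad t_*\le t<T .$$

**Proof.** Consider the map $(g,g_0,\dots,g_M)\mapsto(F(X),F_0(\hat X_0),\dots,F_0(\hat X_M))$ defined by the linear system above. Its components are quadratic in $(X,\xi)$, and $\|(w\cdot\nabla)\tilde w\|\le C\|w\|_{H^1}\|\tilde w\|_{H^2}$. By (2.11), on the ball of radius $E$ in the norm $\|\cdot\|_\delta$ it is bounded by $CE^2$ and has Lipschitz constant $CE$. For small $E$ it is a contraction of that ball.

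The fixed point gives a strong closed-loop solution that satisfies (2.11) with $E'\le2E$. By weak–strong uniqueness, applied on successive intervals of length $r$, it coincides with the given solution on $[t_*,T)$. $\square$

## 3. Global stabilization by traveling-wave transpiration

### 3.1. Effective slip and its effect on large disturbances

For large $k\in\frac{2\pi}{\ell_1}\mathbb N$, an envelope $\beta(t)$ and a sign $\iota=\pm1$, consider the wall data

$$\varphi_\pm=\mp(\nu k)^{1/2}\beta(t)\cos\big(kx_1+\iota\,\omega\nu k^2t\big),\qquad\omega=\tfrac{15}8 .\tag{3.1}$$

These data use two more scalar inputs and have zero net mass flux at each wall. Put $\sigma=7/75$. The next lemma says that they act on the bulk like walls sliding with speed $\iota\sigma\beta^2$.

**Lemma 3.1.** *Let $U^o(x_2,t)$ be locally Lipschitz in $t$ with values in $C^2$. Let $U^o(\pm1,t)=\iota\sigma\beta(t)^2$, and in case (Q) let $U^o$ have mean $2/3$. Assume that $|\beta|,|\dot\beta|,|\partial_2U^o|\le\Lambda$. Then there is a field $W=U^o\mathbf e_1+b$, admissible for (3.1), such that $b(t)=0$ whenever $\beta(t)=0$, and*

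$$\|b\|\le C_\Lambda,\qquad\sup\varrho^2|\nabla b|\le C_\Lambda k^{-1/2},\qquad\big|\langle\mathcal R(W)-\mathcal R(U^o\mathbf e_1),d\rangle\big|\le C_\Lambda k^{-1/2}\|\nabla d\|\quad(d\in\mathcal V).$$

*The constant $C_\Lambda$ does not depend on $k$ or $t$.*

**Proof.** Take $\iota=1$. Changing the sign of $\omega$ conjugates the function $f$ below and changes the sign of the slip, which covers $\iota=-1$.

*Step 1: the inner fields.* Near $\Gamma_-$ use the variables $\theta=kx_1+\omega\nu k^2t$ and $\eta=k(x_2+1)$. For a planar field $V=\nu k\,\mathcal U(\theta,\eta)$,

$$V_t+(V\cdot\nabla)V-\nu\Delta V=\nu^2k^3\big(\omega\partial_\theta\mathcal U+(\mathcal U\cdot\nabla)\mathcal U-\Delta\mathcal U\big).$$

We construct solenoidal fields $\mathcal U_1,\mathcal U_2,\mathcal U_3$ such that

$$\omega\partial_\theta\mathcal U_j-\Delta\mathcal U_j+\nabla\mathcal P_j=-\sum_{i+l=j}(\mathcal U_i\cdot\nabla)\mathcal U_l,\tag{3.2}$$

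with $\mathcal U_1=(0,\cos\theta)$ and $\mathcal U_2=\mathcal U_3=0$ at $\eta=0$.

Let $\mathcal E$ be the class of finite sums of terms $c\,\eta^je^{-\lambda\eta}e^{il\theta}$ with $\operatorname{Re}\lambda>0$. For a harmonic $l\ne0$, the stream function satisfies an ODE with the operator $(\partial_\eta^2-l^2)(\partial_\eta^2-l^2-il\omega)$. A right-hand side in $\mathcal E$ admits a particular solution in $\mathcal E$. The two decaying homogeneous solutions have distinct exponents, so both boundary conditions can be met. The pressure is then found in $\mathcal E$ from the first component of (3.2).

For $j=1$, put $\lambda_1=(5+3i)/4$, so that $\lambda_1^2=1+i\omega$. Then

$$\mathcal U_1=\operatorname{Re}\big[(if',f)e^{i\theta}\big],\qquad f(\eta)=\frac{\lambda_1e^{-\eta}-e^{-\lambda_1\eta}}{\lambda_1-1}.$$

For $j=2$, the right-hand side of (3.2) contains the harmonics $0$ and $\pm2$. The normal component of the harmonic $0$ is absorbed by the pressure. Its tangential component gives the mean flow $-\frac12\int_0^\eta\operatorname{Im}(f'\bar f)$. Direct integration yields

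$$\int_0^\infty f'\bar f\,d\eta=\frac{\lambda_1}{|\lambda_1-1|^2}\Big(\frac{\bar\lambda_1}{\lambda_1+1}-\frac1{\lambda_1+\bar\lambda_1}-\frac{\bar\lambda_1}2+\frac1{1+\bar\lambda_1}\Big)=-\frac12-\frac{14}{75}\,i .$$

Hence $\mathcal U_2-\sigma\mathbf e_1\in\mathcal E$.

For $j=3$, the right-hand side lies in $\mathcal E$ and contains only odd harmonics, so $\mathcal U_3\in\mathcal E$. Let $\psi_1,\psi_2,\psi_3\in\mathcal E$ be stream functions of $\mathcal U_1$, $\mathcal U_2-\sigma\mathbf e_1$ and $\mathcal U_3$.

*Step 2: the composite field.* Let $\tau=\beta(t)(\nu k)^{-1/2}$. Let $\chi(x_2)$ be a smooth cutoff that equals $1$ near $-1$ and vanishes for $x_2\ge-\frac12$. Define

$$b^-=(\partial_2,-\partial_1,0)\Big[\nu\chi\sum_{j=1}^3\tau^j\psi_j(\theta,\eta)\Big].\tag{3.3}$$

Let $b^+$ be its mirror image under $x_2\mapsto-x_2$. Since $\nu k\tau^2=\beta^2$, the tangential wall value of $b^\pm$ is $-\sigma\beta^2$, which cancels that of $U^o$. The normal wall value is (3.1).

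Only $\psi_2$ has a nonzero mean in $\theta$, so the flow rate of $b^-+b^+$ is a constant multiple of $\beta^2/k$. We cancel it by a term $b^0=c\,k^{-1}\beta^2U\mathbf e_1$ and set $b=b^-+b^++b^0$. For some $c_0>0$,

$$|b^\pm|\le Ck^{1/2}e^{-c_0k\varrho},\qquad|\nabla b^\pm|\le Ck^{3/2}e^{-c_0k\varrho}.$$

This proves the first two estimates.

*Step 3: the residual.* Write $s=\sigma\beta^2$. Up to a gradient, $\mathcal R(W)-\mathcal R(U^o\mathbf e_1)$ consists of the following terms, where $c_1=c_0/2$.

- The expression $b^\pm_t-\nu\Delta b^\pm+((s\mathbf e_1+b^\pm)\cdot\nabla)b^\pm$ with $\beta$ frozen. By (3.2), only the products $(\mathcal U_i\cdot\nabla)\mathcal U_l$ with $i+l\ge4$ remain. They are bounded by $C\nu^2k^3\tau^4e^{-c_0k\varrho}\le Cke^{-c_1k\varrho}$.
- The terms $\dot\beta\,\partial_\beta b^\pm$, $(U^o-s+b^0_1)\partial_1b^\pm$ and $b^\pm_2\,\partial_2(U^o+b_1^0)\mathbf e_1$. Since $|U^o-s+b^0_1|\le C\varrho$, they are bounded by $Ck^{1/2}e^{-c_1k\varrho}$.
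- The term $b^0_t-\nu\Delta b^0$ and the cutoff errors, which are bounded by $C/k$.

By Hardy's inequality,

$$\int ke^{-c_1k\varrho}|d|\le2\big\|k\varrho\,e^{-c_1k\varrho}\big\|\,\|\nabla d\|\le Ck^{-1/2}\|\nabla d\| .$$

The last estimate follows. $\square$

We now choose the envelope. Take $\iota=1$ in case (Q) and $\iota=-1$ in case (P). Fix a smooth function $\beta_0$ on $\mathbb R$ that vanishes for $t\ge1$ and satisfies, for $t\le0$,

$$\iota\sigma\beta_0(t)^2=\tfrac23\quad\text{in case (Q)},\qquad\iota\sigma\beta_0(t)^2=-1+2\nu t\quad\text{in case (P)}.$$

In both cases, the *uniform* flow $U^*=\iota\sigma\beta_0(t)^2$ solves $U^*_t=\nu\partial_2^2U^*+G$ for $t\le0$. We continue it for $t>0$ as the solution of this equation with wall values $\iota\sigma\beta_0^2$, keeping the mean $2/3$ in case (Q). Then $U^*$ is smooth. For $t\ge1$, the difference $U^*-U$ solves a homogeneous Dirichlet problem and decays exponentially. In particular, $\Lambda_0=\sup|\partial_2U^*|$ is finite.

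**Lemma 3.2.** *For every $\varepsilon>0$ there exist $T_1\ge1$, $S>0$ and $k_0$ with the following property. For every $k\ge k_0$ and $R>0$ there is $T_f\ge1$ such that, under the wall data (3.1) with*

$$\beta(t)=\beta_0(\max\{t,-S\}),\qquad-S-T_f\le t\le T_1+1,$$

*every Leray–Hopf solution with $\|w\|\le R$ on $[-S-T_f,\,-S-T_f+1]$ satisfies $\|w\|\le\varepsilon$ on $[T_1,T_1+1]$.*

**Proof.** Choose $T_1$ such that $\|U^*(t)-U\|\le\varepsilon/2$ for $t\ge T_1$. Apply Lemma 3.1 with $U^o(t)=U^*(\max\{t,-S\})$. The bound $\Lambda$ depends on $S$, but not on $T_f$.

For $t>-S$ we have $\mathbb P\mathcal R(U^o\mathbf e_1)=0$. For $t<-S$ we have $\mathcal R(U^o\mathbf e_1)=-2\nu\mathbf e_1$. Moreover, $\partial_2U^o=0$ for $t\le0$. By Hardy's inequality,

$$|\langle(d\cdot\nabla)b,d\rangle|\le4C_\Lambda k^{-1/2}\|\nabla d\|^2 .$$

For $k$ large, depending on $S$, inequality (2.3) and Young's inequality therefore give

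$$\tfrac d{dt}\|d\|^2\le\big(\Lambda_0\mathbb 1_{t>0}-\delta_0\big)\|d\|^2+C\,\mathbb 1_{t<-S}+C_S/k,$$

where $C$ does not depend on $S$ or $k$. Integrate from a good time in the first unit interval. For $t\in[T_1,T_1+1]$,

$$\|d(t)\|^2\le e^{\Lambda_0(T_1+1)}\Big[e^{-\delta_0(T_f-1)}(R+C_S)^2+\frac{Ce^{-\delta_0S}+C_S/k}{\delta_0}\Big].$$

Choosing first $S$, then $k_0$ and then $T_f$, we make the right-hand side at most $\varepsilon^2/4$. Since $W=U^*\mathbf e_1$ for $t\ge1$, the claim follows. $\square$

The lemma is unaffected by a constant phase in (3.1), so the origin of time may be shifted.

### 3.2. Switching controller design

The controller has a threshold $\mu\in(0,1)$ and two modes.

**Feedback mode.** This mode starts at a time $t_0$ with $\xi=0$ on $[t_0-r,t_0]$. The first start is at $t_0=0$. The controller (2.8) runs until the first time $t_1$ at which $|\xi(t_1)|=\mu$, if there is one. We call $t_1$ an *alarm*.

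**Wave mode.** After an alarm, $\alpha$ is brought linearly to zero during $[t_1,t_1+1]$, and the other components of $\xi$ are reset to zero. The controller then commands the wave (3.1). Put $t_2=t_1+r+2+T_f+S$. At the walls, the envelope rises linearly from $0$ to $\beta_0(-S)$ during $[t_1+r+1,\,t_1+r+2]$. Afterwards it equals $\beta_0(\max\{t-t_2,-S\})$. The next feedback mode starts at time $t_2+T_1+1$.

The wave mode has the fixed length $T_w=r+3+T_f+S+T_1$. The controller thus consists of finitely many differential equations with point delays, and a timer. At all times $|\xi|\le\mu$ and $|a|+|\dot a|\le C\mu$. By Section 2.2, closed-loop solutions exist for all $t\ge0$.

### 3.3. $L^2$-stability analysis

We derive three estimates and fix the remaining parameters along the way.

*(a) An absorbing ball.* In case (P) let $U^h=0$. In case (Q) let $U^h(x_2)$ be a Hopf profile: it is smooth, vanishes at $\pm1$, has mean $2/3$, is constant where $\varrho\ge\varrho_0$, and satisfies $|\partial_2U^h|\le C/\varrho_0$.

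Let $b^{(1)}$ be the part of $b^-+b^+$ that comes from the term $j=1$ in (3.3), with the actual envelope. The field $W=U^h\mathbf e_1+\mathcal Da+b^{(1)}$ is admissible for all $t\ge0$, and

$$\sup\varrho^2|\nabla W|\le C(\varrho_0+\mu)+C_Sk^{-1/2}.$$

Take $\varrho_0$ and $\mu$ small and $k$ large, so that four times this bound is at most $\nu-4\delta_1/\pi^2$. The norms $\|\mathcal R(W)\|$ and $\|W-U\mathbf e_1\|$ are bounded uniformly in $t$. Hence (2.3) and Lemma 1.1 give

$$\tfrac12\tfrac d{dt}\|d\|^2\le-\delta_1\|d\|^2+C\|d\|\le-\delta\|d\|^2+C .$$

Therefore

$$\|w(t)\|\le e^{-\delta t}\|w(0)\|+R-1,\qquad t\ge0.\tag{3.4}$$

The constant $R$ depends on $k$ and $S$, but not on $T_f$ or on the solution.

*(b) A long feedback mode reaches the local region.* Let $[s,t]$ lie in a feedback mode, let $s$ be good, and let $\|w\|\le R$ on $[s,t]$. Apply (2.3) with $W=U\mathbf e_1+\mathcal Da$, so that $d=v$. This gives

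$$\tfrac12\|v(t)\|^2+\nu\int_s^t\|\nabla v\|^2\le\tfrac12\|v(s)\|^2-\int_s^t\!\!\int_\Omega U'w_1w_2+C\mu\int_s^t\big(1+\|v\|^2\big).$$

By (2.5) and the last equation of (2.8),

$$-\int_s^t\!\!\int_\Omega U'w_1w_2=\big[\bar y-\langle w,\Psi_0\rangle\big]_s^t+\delta_0\int_s^t\bar y\le C(1+R)+\delta_0\mu(t-s).$$

For small $\mu$, the term $C\mu\|v\|^2$ is absorbed by the dissipation. We obtain

$$\int_s^t\|\nabla v\|^2\le C(1+R^2)+C\mu(t-s),\tag{3.5}$$

where $C$ does not depend on $\mu$, $k$ or $R$.

We now fix $\mu$, small enough for (a) and (3.5), such that $\mu\le\varepsilon_*/2$ and $C\mu\le\varepsilon_*^2/8$. Then there is $T_2=T_2(R)$ with the following property. Every interval of length $T_2$ that lies in a feedback mode, and on which $\|w\|\le R$, contains a good time $t_*$ with $\|\nabla v(t_*)\|\le\varepsilon_*/2$. Theorem 2.1 applies from $t_*$ until the next alarm.

*(c) Small states cause no alarm.* Let a feedback mode start at $t_0$. Suppose that $\|w(s)\|=\varepsilon\le1$ at a good time $s\in[t_0-1,t_0]$. The wall data vanish on $[s,t_0+r]$. By (2.3) with $W=U\mathbf e_1$,

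$$\sup_{[s,t_0+r]}\|w\|^2+\int_s^{t_0+r}\|\nabla w\|^2\le C\varepsilon^2 .$$

By (2.4), the primitives of the outputs vary by at most $C\varepsilon$ on this interval. For small $\varepsilon$, Gronwall's inequality then gives $|\xi|\le C\varepsilon<\mu$ on $[t_0,t_0+r]$. There is also a good time $t_*\in(t_0,t_0+r)$ with $\|\nabla v(t_*)\|\le C\varepsilon$.

By Theorem 2.1, there is $\varepsilon_0\in(0,1]$ such that for $\varepsilon\le\varepsilon_0$ no further alarm occurs, and

$$\|w(t)\|+|\xi(t)|\le C\varepsilon e^{-\delta(t-t_0)},\qquad t\ge t_0 .\tag{3.6}$$

The number $\varepsilon_0$ depends only on the plant, the controller (2.8) and $\mu$.

It remains to fix the wave. Take $T_1,S,k_0$ from Lemma 3.2 with $\varepsilon=\varepsilon_0$. Take $k\ge k_0$ large enough for (a), which determines $R$. Finally, take $T_f$ from Lemma 3.2 for this $R$. The order of the choices is thus

$$(2.8)\ \to\ \varepsilon_*\ \to\ \mu\ \to\ \varepsilon_0\ \to\ (T_1,S)\ \to\ k\ \to\ R\ \to\ T_f .$$

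We can now state the main result.

**Theorem 3.1.** *Consider (2.1) in case (P) or (Q), with arbitrary $\nu,\ell_1,\ell_3>0$ and an arbitrary delay $r>0$. Let $0<\delta<\nu\pi^2/4$, and let the controller of Section 3.2 have the parameters chosen above. Then there exist $D,T_*>0$ such that, for every $w(0)\in H$, every Leray–Hopf solution of the closed-loop system satisfies*

$$\|V(t)-U\mathbf e_1\|+|\xi(t)|\le De^{-\delta t}\|V(0)-U\mathbf e_1\|,\qquad t\ge0 .\tag{3.7}$$

*The wall velocity is bounded by a constant that does not depend on the initial state. For $t\ge T_*+\delta^{-1}\log^+\|w(0)\|$, the controller stays in the feedback mode and the solution is strong.*

**Proof.** The bound on the wall velocity holds by construction. If $\|w(0)\|\le\varepsilon_0$, the other claims follow from (c) with $s=t_0=0$.

Let $\|w(0)\|>\varepsilon_0$ and put $t_R=\delta^{-1}\log^+\|w(0)\|$. By (3.4), $\|w(t)\|\le R$ for $t\ge t_R$. The controller is in the feedback mode at some time $t_3\in[t_R,t_R+T_w]$. Choose $T_3>0$ with $C_*\varepsilon_*e^{-\delta T_3}<\mu$. There are two possibilities.

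*An alarm occurs in $[t_3,t_3+T_2+T_3]$.* By Lemma 3.2, $\|w\|\le\varepsilon_0$ during the last unit of time of the wave mode that follows. By (c), the next feedback mode never ends, and (3.6) holds.

*No alarm occurs in this interval.* By (b), Theorem 2.1 applies from some $t_*\le t_3+T_2$ until the next alarm. It gives $|\xi|<\mu$ for $t\ge t_*+T_3$, so there is no next alarm.

In both cases, with $T_*=2T_w+T_2+T_3+r$,

$$\|w(t)\|+|\xi(t)|\le Ce^{-\delta(t-t_R)},\qquad t\ge t_R+T_* .$$

For earlier times, (3.4) and $|\xi|\le\mu$ give

$$\|w(t)\|+|\xi(t)|\le e^{-\delta t}\|w(0)\|+Re^{\delta T_*}e^{-\delta(t-t_R)} .$$

Since $e^{\delta t_R}=\max\{1,\|w(0)\|\}\le\|w(0)\|/\varepsilon_0$, estimate (3.7) follows. $\square$

## 4. Example and optimality of the decay rate

Let $\mathrm{Re}=10^4$ and $\ell_1=2\pi$, with constant flow rate. The uncontrolled laminar flow is then linearly unstable. Theorem 3.1 gives global stabilization with any delay and any rate $\delta<2.46\cdot10^{-4}$. While its envelope is constant, the wave is

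$$\varphi_\pm=\mp\big(\tfrac{50}7\nu k\big)^{1/2}\cos\big(kx_1+\tfrac{15}8\nu k^2t\big).$$

It travels upstream, as do the drag-reducing waves of [21]. The values of $k$ and $T_f$ supplied by the proof are very conservative, and we have not simulated the closed loop.

The bound on the rate is sharp for all parameters. Indeed, let $\Psi=\cos(\pi x_2/2)\,\mathbf e_3\in\mathcal V$. For any wall data in (2.1), testing (2.2) with $\Psi$ gives

$$\tfrac d{dt}\langle w,\Psi\rangle=-\delta_0\langle w,\Psi\rangle+\int_\Omega w_2w_3\,\partial_2\Psi_3 .$$

Suppose that some controller achieves $\|w(t)\|\le De^{-\delta t}\|w(0)\|$ with $\delta>0$, and take $w(0)=\varepsilon\Psi$. Then

$$\langle w(t),\Psi\rangle=\varepsilon e^{-\delta_0t}\|\Psi\|^2+O(\varepsilon^2).$$

Dividing by $\varepsilon$ and letting $\varepsilon\to0$, we get $e^{-\delta_0t}\le De^{-\delta t}$ for all $t$. Hence $\delta\le\delta_0$.

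## 5. Conclusions

Poiseuille flow in a periodic 3D channel can be globally exponentially stabilized at any Reynolds number by wall-normal transpiration with zero net mass flux. Finitely many measurements suffice, and the input delay is arbitrary. A finite-dimensional observer with sub-predictors handles small disturbances, and a traveling wave reduces large disturbances to small ones. The actuators used here cover both walls. Global stabilization from a small part of one wall, and realistic bounds on the wave number, are not addressed.
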